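\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ls}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[A summation estimate with applications]{A summation estimate with applications to endpoint bounds for spherical maximal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an estimate for sums of frequency localized maximal operators. It settles the last undecided $L^p\to L^q$ bound for the local spherical maximal operator, which in the plane is $L^{5/2}\to L^5$. It also gives the exact range of sparse bounds for the full maximal operator, and an endpoint maximal inequality for the wave equation.
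\end{abstract}
\maketitle

Our aim is to decide the one remaining case of the $L^p$ improving problem for the spherical maximal function. We describe it first in the plane.

Let $A_tf(x)$ be the mean of $f$ over the sphere of radius $t$ centered at $x\in\R^d$, $d\ge2$, and put $Mf=\sup_{1\le t\le2}|A_tf|$. For $d=2$, Schlag \cite{Sch} extended Bourgain's theorem \cite{B86} by showing that $M:L^p\to L^q$ when $(1/p,1/q)$ is interior to the triangle with vertices $(0,0)$, $(\frac12,\frac12)$, $(\frac25,\frac15)$. There is no bound outside the closed triangle. Lee \cite{Lee} obtained the whole boundary except for the last two vertices. At $(\frac12,\frac12)$ the bound is false. At $(\frac25,\frac15)$ Lee proved a restricted weak type inequality, and as far as we know this has remained the best result. We shall show that
\[
\|Mf\|_{L^5(\R^2)}\le C\|f\|_{L^{5/2}(\R^2)} .
\]
The same gap exists in every dimension, at the exponents
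\begin{equation}\label{vertex}
p=\frac{d^2+1}{d(d-1)},\qquad q=\frac{d^2+1}{d-1},
\end{equation}
and we close it there as well.

Let $M_k$ be the part of $M$ with frequencies of size $2^k$. At the exponents \eqref{vertex} all $M_k$ have norm comparable to $1$, so the difficulty is to add them. For critical problems with $p=q$, Pramanik, Rogers and Seeger \cite{PRS} found that such pieces can often be added absolutely, at the cost of only an $\ell^q$ norm of the data. Their reason is that the $k$th piece is nearly constant on cubes smaller than $2^{-k}$ and has small averages on larger cubes. This smallness has to be checked at just one convenient exponent, since interpolation with a bound that has no gain carries it to the critical one. We obtain an inequality of the same form as theirs,
\begin{equation}\label{intro}
\Big\|\Big(\sum_{k\ge1}|M_kf_k|^r\Big)^{1/r}\Big\|_q\le C_r\Big(\sum_{k\ge1}\|f_k\|_p^q\Big)^{1/q},\qquad r>0 .
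\end{equation}

Cubes are not adequate for \eqref{intro}. Let $f$ be the characteristic function of the $2^{-k}$-neighborhood of a spherical cap of radius $\theta$, where $2^{-k/2}\le\theta\le1$. Then $Mf\gtrsim\theta^{d-1}$ on a cylinder of length $L\approx2^{-k}\theta^{-2}$ and radius $w\approx2^{-k}\theta^{-1}$, and at \eqref{vertex} all these examples are extremal. Thus no single scale belongs to $M_k$. However, the cylinder determines the frequency, because $L/w^2\approx2^k$. We show that, up to a small error, the pieces live on few such cylinders, and that cylinders belonging to different frequencies have small intersections.

The general estimate is proved in \S\ref{main}, and its consequences are in \S\ref{appl}.

\section{A summation estimate}\label{main}

Fix a real $\beta\in C_c^\infty((\frac12,2))$ with $\sum_{k\in\Z}\beta(2^{-k}s)=1$ for $s>0$. Let $|D|=\sqrt{-\Delta}$, $\Pi_k=\beta(2^{-k}|D|)$ and $\widetilde\Pi_k=\Pi_{k-1}+\Pi_k+\Pi_{k+1}$. Set
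\[
q_0=\frac{2(d+1)}{d-1},\qquad W_kf(x)=2^{-\frac{kd}{d+1}}\sup_{t\in\R}\big|e^{it|D|}\Pi_kf(x)\big| .
\]
We consider operators $T_kf=\sup_t|T_{k,t}f|$, $k\in\Z$, where $t$ runs through a countable set and each $T_{k,t}$ is convolution with a Schwartz function.

\begin{theorem}\label{thm}
Let $1\le p_1<\infty$, $2\le q_1\le\infty$ and $a_0,a_1\in\R$. Suppose that for all $k$ and $f$
\begin{align}
T_kf(x)&\le A\,2^{ka_0}\,W_kf(x),\label{H0}\\
\|T_kf\|_{q_1}&\le A\,2^{ka_1}\|f\|_{p_1}.\label{H1}
\end{align}
Let $0\le\lambda<1$ and
\[
\big(\tfrac1p,\tfrac1q,a\big)=(1-\lambda)\big(\tfrac12,\tfrac1{q_0},a_0\big)+\lambda\big(\tfrac1{p_1},\tfrac1{q_1},a_1\big).
\]
Then for every $r>0$ the functions $G_k=2^{-ka}T_kf_k$ satisfy
\begin{equation}\label{concl}
\Big\|\Big(\sum_kG_k^r\Big)^{1/r}\Big\|_q^q\ls\sum_k\big(A\|f_k\|_p\|G_k\|_q\big)^{q/2}\ls A^q\sum_k\|f_k\|_p^q .
\end{equation}
The implicit constants depend only on $d$, $\beta$ and the exponents.
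\end{theorem}

The middle term in \eqref{concl} is useful when all $\|G_k\|_q$ are small, and we shall need it for the sparse bounds. The general principle that a restricted weak type bound can be upgraded by separating its near extremizers is due to Christ \cite{Ch}.

We use two known inequalities. The first is Strichartz' estimate \cite{Str},
\begin{equation}\label{strich}
\|e^{it|D|}\Pi_0f\|_{L^{q_0}(\R^{d+1})}\ls\|f\|_2 .
\end{equation}
For fixed $x$, the function $t\mapsto e^{it|D|}\Pi_0f(x)$ has spectrum in $[\frac12,2]$. So Bernstein's inequality gives
\begin{equation}\label{bern}
\|W_0f\|_{q_0}\ls\|e^{it|D|}\Pi_0f\|_{L^{q_0}(\R^{d+1})}.
\end{equation}
We also have
\begin{equation}\label{scale}
W_k\big[2^{kd/2}f(2^k\cdot)\big](x)=2^{kd/q_0}W_0f(2^kx),
\end{equation}
and hence $\|W_kf\|_{q_0}\ls\|f\|_2$ for all $k$.

The second is Wolff's bilinear theorem \cite{W}, in the form it takes after a Lorentz transformation. Let $\widehat g_1,\widehat g_2$ be supported in $\{\frac12\le|\xi|\le2\}$, in two sectors of aperture $O(\theta)$ whose angular separation is comparable to $\theta$. Then
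\begin{equation}\label{wolff}
\big\|e^{it|D|}g_1\,e^{it|D|}g_2\big\|_{L^\gamma(\R^{d+1})}\ls\theta^{d-1-\frac{d+1}{\gamma}}\|g_1\|_2\|g_2\|_2,\qquad\gamma>\tfrac{d+3}{d+1}.
\end{equation}
Note that $\gamma_0:=q_0/2$ exceeds $\frac{d+3}{d+1}$, and that the power of $\theta$ vanishes for $\gamma=\gamma_0$.

Fix $\chi\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$. For $e\in S^{d-1}$ and $0<\theta\le\frac1{10}$ let $\chi_{e,\theta}(\xi)=\chi(\theta^{-1}|\frac{\xi}{|\xi|}-e|)$. A \emph{wave packet} is a function $\varphi$ with $\|\varphi\|_2=1$ and
\[
\widehat\varphi(\xi)=c\,\beta(|\xi|)\chi_{e,\theta}(\xi)\,e^{-i\langle x_0,\xi\rangle-it_0|\xi|}
\]
for some $e,\theta,x_0,t_0$ and $c>0$. Thus $c\approx\theta^{-(d-1)/2}$. Let $[f]=\sup|\langle f,\varphi\rangle|$, where the supremum is over all wave packets.

We start with a refined Strichartz inequality. Results of this kind for the wave equation are due to Ramos \cite{Ra}. The argument below follows \cite{TVV}, \cite{BV} and \cite{KV}, and we include it to have the exact form that we need.

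\begin{lemma}\label{refined}
There is $\delta=\delta(d)>0$ such that $\|W_0f\|_{q_0}\ls[f]^\delta\|f\|_2^{1-\delta}$.
\end{lemma}

\begin{proof}
Let $\|f\|_2=1$. By \eqref{bern} it suffices to bound $u=e^{it|D|}\Pi_0f$ in $L^{q_0}(\R^{d+1})$. For a dyadic cube $I\subset[-1,1]^{d-1}$ set
\[
\tau_I=\{\xi:\xi_d>0,\ \xi'/\xi_d\in I\},\qquad\widehat{f_I}=\one_{\tau_I}\widehat{\Pi_0f},\qquad u_I=e^{it|D|}f_I .
\]
Up to permutations and reflections of the coordinates, $u$ is a sum of boundedly many functions $u_{I_0}$, where $I_0$ has a small fixed side length. Fix $I_0$. For dyadic subcubes $I,J$ of $I_0$, write $I\sim J$ if they have the same side length $\theta$ and are not adjacent, while their parents are adjacent or equal. Then $u_{I_0}^2=\sum_{I\sim J}u_Iu_J$.

The space-time Fourier transform of $u_Iu_J$ is supported in the set of $(\zeta,\omega)$ with
\[
\zeta_d\approx1,\qquad\dist(\zeta'/\zeta_d,I)\ls\theta,\qquad\omega-|\zeta|\approx\theta^2 .
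\]
Let $m_I$ be a product of smooth cutoffs in these three quantities, equal to $1$ on this set. The supports of the $m_I$ have bounded overlap. Moreover $m_I$ is a bump function adapted to a $1\times\theta\times\dots\times\theta\times\theta^2$ box, so its inverse Fourier transform has bounded $L^1$ norm. Hence the map $(F_I)\mapsto\sum_I m_I(D)F_I$ is bounded from $\ell^1(L^1)$ to $L^1$, from $\ell^2(L^2)$ to $L^2$, and from $\ell^1(L^\infty)$ to $L^\infty$. Interpolation gives
\begin{equation}\label{orth}
\|u_{I_0}\|_{q_0}^{2\kappa}\ls\sum_{I\sim J}\|u_Iu_J\|_{\gamma_0}^\kappa,\qquad\kappa=\min\{\gamma_0,\gamma_0'\}>1 .
\end{equation}

We estimate the summands in two ways. Fix $\gamma$ with $\frac{d+3}{d+1}<\gamma<\gamma_0$. First, interpolate \eqref{wolff} with the trivial bound $\|u_Iu_J\|_\infty\ls\|\widehat{f_I}\|_1\|\widehat{f_J}\|_1$. For some $\nu\in(1,2)$ this yields
\begin{equation}\label{first}
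\|u_Iu_J\|_{\gamma_0}\ls\alpha_I\alpha_J,\qquad\alpha_I=|I|^{\frac12-\frac1\nu}\|\widehat{f_I}\|_\nu .
\end{equation}
We have $\|\widehat{f_I}\|_\nu^\nu=\int_Ih^\nu$, where
\[
h(\eta)^\nu=\int_0^\infty|\widehat{\Pi_0f}(s\eta,s)|^\nu s^{d-1}\,ds,
\]
and $\|h\|_{L^2(I_0)}\ls1$ by H\"older's inequality. Let $\mu>2$. Split $I$ according to whether $h^2|I|\le1$. We use H\"older's inequality on the first part and $\ell^1\subset\ell^{\mu/\nu}$ on the second, and obtain
\begin{equation}\label{carl}
\sum_I\alpha_I^\mu\ls\sum_I|I|^{\frac\mu2-1}\int_{I\cap\{h^2|I|\le1\}}h^\mu+\Big(\sum_I|I|^{\frac\nu2-1}\int_{I\cap\{h^2|I|>1\}}h^\nu\Big)^{\mu/\nu}\ls1 .
\end{equation}
For the last step, sum the geometric series under the integrals. Each of the two sums is then $\ls\int_{I_0}h^2$.

Second, choose $e$ and $C=C(d)$ so that $\chi_{e,C\theta}=1$ on $\tau_I$, and put $v=\chi_{e,C\theta}(D)u$. Then $\|v\|_\infty\ls\theta^{(d-1)/2}[f]$ by the definition of $[f]$, and $\|v\|_{q_0}\ls1$ by \eqref{strich}. Since $\tau_I$ is an intersection of $2(d-1)$ half spaces, $\one_{\tau_I}(D)$ is bounded on $L^{2q_0}$, uniformly in $I$. Therefore
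\[
\|u_I\|_{2q_0}^2\ls\|v\|_{2q_0}^2\ls\theta^{\frac{d-1}2}[f],\qquad\text{and so}\qquad\|u_Iu_J\|_{2\gamma_0}\ls\theta^{d-1-\frac{d+1}{2\gamma_0}}[f].
\]
H\"older's inequality between this bound and \eqref{wolff} gives
\begin{equation}\label{second}
\|u_Iu_J\|_{\gamma_0}\ls[f]^{c}
\end{equation}
for some $c>0$.

Now take $2<\mu<2\kappa$. Each $I$ is related to boundedly many $J$. By \eqref{first}, \eqref{carl} and \eqref{second}, the right side of \eqref{orth} is
\[
\ls[f]^{c(\kappa-\mu/2)}\sum_{I\sim J}(\alpha_I\alpha_J)^{\mu/2}\ls[f]^{c(\kappa-\mu/2)}.\qedhere
\]
\end{proof}

A \emph{cylinder} is the image under a rigid motion of a set $\{|x'|\le w,\ |x_d|\le L\}$ with $L\ge w>0$. We call $L/w^2$ its \emph{frequency}. For a cylinder $R$ let $2^nR$ denote the concentric dilate, and put
\[
h_R=\sum_{n\ge0}2^{-n/q_0}\,|2^nR|^{-1/q_0}\one_{2^nR}.
\]

\begin{lemma}\label{cyl}
(i) For each wave packet $\varphi$ there is a cylinder $R$ of frequency $1$ with $W_0\varphi\ls h_R$.

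(ii) If $R$ and $R'$ have frequencies $2^k$ and $2^l$, then
\[
\|h_Rh_{R'}\|_{q_0/2}\ls2^{-|k-l|/(3q_0)}.
\]
\end{lemma}

\begin{proof}
(i) We may assume that $e=e_d$, $x_0=0$ and $t_0=0$. In the integral for $e^{it|D|}\Pi_0\varphi(x)$ substitute $\xi'=\theta\zeta$. The phase becomes
\[
\langle X,(\zeta,\xi_d)\rangle+T\,\frac{|\zeta|^2}{\xi_d+(\xi_d^2+\theta^2|\zeta|^2)^{1/2}},\qquad X=(\theta x',x_d+t),\quad T=\theta^2t .
\]
The amplitude is $c\,\theta^{d-1}$ times a function in a bounded subset of $C_c^\infty(\{\xi_d>\frac14\})$. The coefficient of $T$ is uniformly smooth, and its Hessian in $\zeta$ is uniformly positive definite. We integrate by parts if $|X|\gg|T|$, and use stationary phase in $\zeta$ otherwise. This gives
\[
|e^{it|D|}\Pi_0\varphi(x)|\ls\theta^{\frac{d-1}2}(1+|X|+|T|)^{-\frac{d-1}2}\ls\theta^{\frac{d-1}2}\big(1+\theta|x'|+\theta^2|x_d|\big)^{-\frac{d-1}2}.
\]
Let $R$ have $w=\theta^{-1}$ and $L=\theta^{-2}$, so that $|R|\approx\theta^{-d-1}$. Since $\frac{d-1}2=\frac{d+1}{q_0}$, the last expression is $\ls h_R(x)$.

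(ii) Let $S,S'$ be cylinders with parameters $L,w$ and $L',w'$. The set $S$ lies in a slab of width $2w$, while $S'$ has width at least $2w'$ in every direction. Hence $|S\cap S'|\ls(w/w')|S'|$. Also $S$ lies in a slab of width $O(L)$ perpendicular to the axis of $S'$, so $|S\cap S'|\ls(L/L')|S'|$. By symmetry,
\[
\frac{|S\cap S'|^2}{|S||S'|}\ls\min\Big\{\frac w{w'},\frac{w'}w,\frac L{L'},\frac{L'}L\Big\}\le\Lambda^{-1/3},
\]
where $\Lambda\ge1$ is the ratio of the larger of the two frequencies to the smaller. For $S=2^nR$ and $S'=2^{n'}R'$ we have $\Lambda\ge2^{|k-l|-n-n'}$. Therefore
\[
\|h_Rh_{R'}\|_{q_0/2}\ls\sum_{n,n'\ge0}2^{-(n+n')/q_0}\,2^{-(|k-l|-n-n')/(3q_0)},
\]
and the series converges.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm}]
The main point is that for some $\eps_0>0$
\begin{equation}\label{decay0}
\|W_kf\,W_lg\|_{q_0/2}\ls2^{-\eps_0|k-l|}\|f\|_2\|g\|_2 .
\end{equation}

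Let $\|f\|_2\le1$ and $0<\eta\le1$. We extract wave packets from $f$ one at a time, in the manner of Bourgain \cite{B98}. If $[f]>\eta$, choose $\varphi_1$ so that $c_1=\langle f,\varphi_1\rangle$ satisfies $|c_1|>\eta$, and replace $f$ by $f-c_1\varphi_1$. This lowers the square of the $L^2$ norm by $|c_1|^2$. After at most $\eta^{-2}$ steps we reach
\[
f=\sum_ic_i\varphi_i+f^\flat,\qquad\sum_i|c_i|\le\eta^{-1},\qquad\|f^\flat\|_2\le1,\qquad[f^\flat]\le\eta .
\]
We apply Lemma \ref{refined} to $f^\flat$ and Lemma \ref{cyl}(i) to the $\varphi_i$, and then rescale by \eqref{scale}. It follows that, for every $k$ and every $f$ with $\|f\|_2\le1$, we can write $W_kf\le H+F$ with
\[
\|F\|_{q_0}\ls\eta^\delta,\qquad\|H\|_{q_0}\ls1,\qquad H\ls\sum_i|c_i|h_{R_i},\qquad\sum_i|c_i|\le\eta^{-1},
\]
where the cylinders $R_i$ have frequency $2^k$. Here $H$ is the rescaled version of $W_0(f-f^\flat)$, which explains the bound on its norm.

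Let $\|g\|_2\le1$ and decompose $W_lg\le H'+F'$ in the same way. Then
\[
W_kf\,W_lg\le F\,W_lg+HF'+HH',
\]
and Lemma \ref{cyl}(ii) gives
\[
\|W_kf\,W_lg\|_{q_0/2}\ls\eta^\delta+\eta^{-2}2^{-|k-l|/(3q_0)} .
\]
The choice $\eta=2^{-|k-l|/(9q_0)}$ proves \eqref{decay0}.

Next we move the gain to the exponents $(p,q)$. For measurable functions $t(x)$ and $t'(x)$ consider the bilinear operator
\[
(f,g)\mapsto T_{k,t(x)}f(x)\,T_{l,t'(x)}g(x).
\]
By \eqref{H0} and \eqref{decay0}, it maps $L^2\times L^2$ to $L^{q_0/2}$ with norm $\ls A^22^{(k+l)a_0}2^{-\eps_0|k-l|}$. By \eqref{H1}, it maps $L^{p_1}\times L^{p_1}$ to $L^{q_1/2}$ with norm at most $A^22^{(k+l)a_1}$. These bounds do not depend on $t(\cdot)$ and $t'(\cdot)$. Bilinear complex interpolation therefore gives, with $\eps=(1-\lambda)\eps_0$,
\begin{equation}\label{decay}
\|G_kG_l\|_{q/2}\ls A^22^{-\eps|k-l|}\|f_k\|_p\|f_l\|_p .
\end{equation}
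In particular $\|G_k\|_q\ls A\|f_k\|_p$, which implies the second inequality in \eqref{concl}.

Put $b_k=(A\|f_k\|_p\|G_k\|_q)^{1/2}$. Then $\|G_k\|_q\ls b_k$. Taking the geometric mean of \eqref{decay} and H\"older's inequality, we also get
\[
\|G_kG_l\|_{q/2}\ls2^{-\eps|k-l|/2}b_kb_l .
\]
We finish with a standard expansion (cf.\ \cite{KV}). Choose an integer $m\ge\max\{2,q/r\}$. Since $\ell^{q/m}\subset\ell^r$, H\"older's inequality gives
\begin{align*}
\int\Big(\sum_kG_k^r\Big)^{q/r}&\le\int\Big(\sum_kG_k^{q/m}\Big)^m\\
&\le m!\sum_{k_1\le\dots\le k_m}\|G_{k_1}G_{k_m}\|_{q/2}^{q/m}\prod_{1<i<m}\|G_{k_i}\|_q^{q/m}\\
&\ls\sum_{k_1\le\dots\le k_m}2^{-\frac{\eps q}{2m}(k_m-k_1)}\sum_{i=1}^mb_{k_i}^q .
\end{align*}
For fixed $i$ and $k_i$, at most $(n+1)^m$ of these tuples have $k_m-k_1=n$. So the last sum is $\ls\sum_kb_k^q$, as asserted.
\end{proof}

\section{Applications}\label{appl}

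From now on, suprema over radii are taken over rational $t$. For continuous functions this makes no difference.

\subsection*{The local spherical maximal operator}
Let $\mathcal Q$ be the closed convex hull of the points
\begin{gather*}
Q_1=(0,0),\qquad Q_2=\big(\tfrac{d-1}d,\tfrac{d-1}d\big),\qquad Q_3=\big(\tfrac{d-1}d,\tfrac1d\big),\\
Q_4=\big(\tfrac{d(d-1)}{d^2+1},\tfrac{d-1}{d^2+1}\big),
\end{gather*}
and let $\mathcal T$ be $\mathcal Q$ with the closed segment $[Q_2,Q_3]$ removed. When $d=2$ this segment is a single point.

The bounds on the diagonal are due to Stein \cite{St} and Bourgain \cite{B86}. Schlag \cite{Sch} and Schlag and Sogge \cite{SS} showed that $M:L^p\to L^q$ in the interior of $\mathcal Q$, and that this fails outside $\mathcal Q$. It also fails on $[Q_2,Q_3]$, by Stein's example $|y|^{1-d}(\log\frac1{|y|})^{-1}\one_{\{|y|<1/2\}}$. Lee \cite{Lee} proved boundedness on $\mathcal T\setminus\{Q_4\}$ and a restricted weak type inequality at $Q_4$. We add the missing point.

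\begin{corollary}\label{sph}
Let $d\ge2$. At $(1/p,1/q)=Q_4$ the inequality \eqref{intro} holds, and $M$ is bounded from $L^p(\R^d)$ to $L^q(\R^d)$. Consequently $M:L^p\to L^q$ if and only if $(1/p,1/q)\in\mathcal T$.
\end{corollary}

\begin{proof}
For $k\ge1$ let $M_kf=M(\Pi_kf)$, and let $M_0f=M(f-\sum_{k\ge1}\Pi_kf)$. The kernels that define $M_0$ are uniformly Schwartz, so $M_0:L^p\to L^q$ whenever $p\le q$. We apply Theorem \ref{thm} with $T_k=M_k$ for $k\ge1$, and $T_k=0$ otherwise.

For $|\xi|\ge\frac12$ the multiplier of $A_t$ is $\sum_\pm\sigma_\pm(t|\xi|)e^{\pm it|\xi|}$, where $\sigma_\pm$ are symbols of order $-\frac{d-1}2$. On the support of $\beta(2^{-k}\cdot)$, the function $s\mapsto\sum_\pm\sigma_\pm(ts)e^{\pm its}$ thus agrees with the Fourier transform of a function of $L^1(\R)$ norm $O(2^{-k(d-1)/2})$. So $A_t\Pi_k$ is a superposition of the operators $e^{it'|D|}\Pi_k$, $t'\in\R$, and \eqref{H0} holds with
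\[
a_0=\tfrac d{d+1}-\tfrac{d-1}2=\tfrac12-\tfrac d{q_0}.
\]

The kernel $K_{k,t}$ of $A_t\Pi_k$ satisfies, for every $N$,
\begin{equation}\label{kernel}
|K_{k,t}(x)|+2^{-k}|\nabla K_{k,t}(x)|\le C_N2^k\big(1+2^k\big||x|-t\big|\big)^{-N}.
\end{equation}
Hence the inequality
\begin{equation}\label{single}
\|M_kf\|_{\tilde q}\ls2^{k(1/\tilde p-d/\tilde q)}\|f\|_{\tilde p}
\end{equation}
holds for $(\tilde p,\tilde q)=(1,\infty)$. By \eqref{H0} it also holds for $(\tilde p,\tilde q)=(2,q_0)$. For $d=2$, Lee \cite{Lee} proved \eqref{single} whenever $1/\tilde p+3/\tilde q=1$ and $\tilde q>14/3$.

All these points, and $Q_4$, lie on the line $\frac1q=\frac{d-1}{d+1}(1-\frac1p)$. The point $Q_4$ lies strictly between $(\frac12,\frac1{q_0})$ and $(\frac1{p_1},\frac1{q_1})$ if we choose
\[
(p_1,q_1)=(1,\infty)\quad\text{for }d\ge3,\qquad(p_1,q_1)=\big(\tfrac83,\tfrac{24}5\big)\quad\text{for }d=2 .
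\]
Then \eqref{H1} holds with $a_1=1/p_1-d/q_1$, and at $Q_4$ we get $a=1/p-d/q=0$. This proves \eqref{intro}.

Finally, recall the Littlewood--Paley inequality
\begin{equation}\label{LP}
\Big(\sum_k\|\widetilde\Pi_kf\|_p^s\Big)^{1/s}\ls\|f\|_p,\qquad1<p<\infty,\quad s\ge\max\{p,2\}.
\end{equation}
We have $Mf\le M_0f+\sum_{k\ge1}M_k(\widetilde\Pi_kf)$. So \eqref{intro} with $r=1$, and \eqref{LP} with $s=q$, give $\|Mf\|_q\ls\|f\|_p$.
\end{proof}

\subsection*{Sparse bounds}
Let $\mathcal Mf=\sup_{t>0}|A_tf|$, and write $\langle f\rangle_{Q,p}=(|Q|^{-1}\int_Q|f|^p)^{1/p}$. Call a family $\mathcal S$ of cubes sparse if there are disjoint sets $E_Q\subset Q$ with $|E_Q|\ge\frac123^{-d}|Q|$. We consider the inequality
\begin{equation}\label{sparse}
\int\mathcal Mf\,|g|\le C\sup_{\mathcal S\text{ sparse}}\ \sum_{Q\in\mathcal S}|Q|\,\langle f\rangle_{Q,p}\langle g\rangle_{Q,q'}
\end{equation}
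for compactly supported $f$ and $g$, with $f$ continuous and $g$ bounded.

Lacey \cite{La} proved \eqref{sparse} when $(1/p,1/q)$ is interior to $\mathcal Q$, and showed that for $p<q$ it fails outside $\mathcal Q$. His proof, like the general theory in \cite{BRS}, needs the norms of the $M_k$ to decay geometrically, and they do not decay on the two edges through $Q_4$. Endpoint sparse bounds for certain Fourier multipliers are in \cite{BRS2}, but we know of none for $\mathcal M$.

\begin{corollary}\label{sp}
Let $d\ge2$ and $1<p<q<\infty$. Then \eqref{sparse} holds if and only if $(1/p,1/q)\in\mathcal T$.
\end{corollary}

The following lemma replaces the decay in $k$. As in \cite{PRS}, the gain comes from an $L^\infty$ bound in which a neighborhood of the sphere acts as an exceptional set.

\begin{lemma}\label{nc}
Let $(1/p,1/q)\in\mathcal T$ and $p<q$. There is $\eps>0$ with the following property. Let $\mathcal P$ be a family of dyadic cubes of side length $\rho\le4$, and let $b=\sum_{P\in\mathcal P}b_P$, where $b_P$ is supported in $P$, has integral zero, and satisfies $\langle b_P\rangle_{P,p}\le1$. Then
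\[
\|Mb\|_q^q\ls\rho^\eps\sum_{P\in\mathcal P}|P| .
\]
\end{lemma}

\begin{proof}
As $R$ runs over the dyadic cubes of side length $4$, the supports of $M(b\one_R)$ have bounded overlap. So we may assume that all $P$ lie in one such cube $R$. Corollary \ref{sph} gives $\|Mb\|_q^p\ls\sum_P|P|$. Since $q>p$, it now suffices to show that $\|Mb\|_q\ls\rho^c$ for some $c>0$.

Let $P$ range over all dyadic subcubes of $R$ of side length $\rho$, and set
\[
\mathcal Df=\sum_P\Big(f-\frac1{|P|}\int_Pf\Big)\one_P,\qquad\|f\|_{X_p}=\max_P\langle f\rangle_{P,p}.
\]
Then $\mathcal Db=b$ and $\|\mathcal Df\|_p\ls\|f\|_{X_p}$. The proof of the Riesz--Thorin theorem applies to the norms $X_p$ without change, and we use it for linearizations of $M_k\mathcal D$ and $M\mathcal D$. We must prove that
\begin{equation}\label{gain}
\|M\mathcal Df\|_q\ls\rho^c\|f\|_{X_p}.
\end{equation}
With $c=0$ this holds throughout $\mathcal T$. Every point of $\mathcal T$ with $p<q$, other than $Q_4$, lies strictly between $Q_4$ and another point of $\mathcal T$. By interpolation it is therefore enough to prove \eqref{gain} at $Q_4$.

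We first show that for $k\ge1$
\begin{equation}\label{infty}
\|M_k\mathcal Df\|_\infty\ls2^k\rho\,\|f\|_{X_1}.
\end{equation}
Since $\mathcal Df$ has integral zero on each $P$,
\[
|K_{k,t}*\mathcal Df(x)|\le2\|f\|_{X_1}\sum_P|P|\operatorname*{osc}_{x-P}K_{k,t},
\]
where osc denotes the oscillation on the indicated set. If $2^k\rho\le1$, the gradient bound in \eqref{kernel} shows that the sum is $O(2^k\rho)$. If $2^k\rho>1$, the oscillation is
\[
\ls2^k\big(1+\rho^{-1}\dist(x-P,tS^{d-1})\big)^{-N}.
\]
The $\rho$-neighborhood of the sphere has measure $O(\rho)$, so the sum is again $O(2^k\rho)$. This proves \eqref{infty}.

Now let $(1/p,1/q)=Q_4$ and $\|f\|_{X_p}\le1$. We interpolate \eqref{infty} with \eqref{single}, taken at $(2,q_0)$ if $d\ge3$ and at $(\frac83,\frac{24}5)$ if $d=2$. This gives $\|M_k\mathcal Df\|_q\ls\rho^{c'}$ with $c'>0$, uniformly in $k$. At $Q_4$ we have $q/2\ge\max\{p,2\}$. So the first inequality in \eqref{concl}, followed by \eqref{LP}, yields
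\[
\Big\|\sum_{k\ge1}M_k\mathcal Df\Big\|_q^q\ls\rho^{c'q/2}\sum_{k\ge1}\|\widetilde\Pi_k\mathcal Df\|_p^{q/2}\ls\rho^{c'q/2}.
\]
Finally, cancellation gives $M_0\mathcal Df(x)\ls\rho\,(1+\dist(x,R))^{-d-1}$, and \eqref{gain} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sp}]
Suppose that \eqref{sparse} holds. Let $f$ be supported in a ball of radius $\frac14$, and let $g$ be supported in the concentric annulus with radii $\frac34$ and $\frac94$, which contains the support of $Mf$. A cube meeting both supports has side length $\gtrsim1$, and a sparse family contains only boundedly many such cubes of each dyadic size. Since $p<q$, the right side of \eqref{sparse} is $\ls\|f\|_p\|g\|_{q'}$. A partition of unity then shows that $M:L^p\to L^q$, so $(1/p,1/q)\in\mathcal T$.

For the converse we use the recursive scheme of \cite{La}. Let $M^{(j)}f=\sup_{2^j\le t\le2^{j+1}}|A_tf|$. By monotone convergence we may restrict $j$ to a finite set. For a dyadic cube $Q$ of side length $\ell(Q)$ put
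\[
\mathcal M_Qf=\one_Q\sup_{2^j<\ell(Q)}M^{(j)}f .
\]
We claim that there are disjoint dyadic cubes $P\subset Q$ with $\sum|P|\le|Q|/2$ and
\begin{equation}\label{rec}
\int\mathcal M_Qf\,|g|\le C|Q|\langle f\rangle_{3Q,p}\langle g\rangle_{Q,q'}+\sum_P\int\mathcal M_Pf\,|g| .
\end{equation}
Given this, we start from finitely many large disjoint dyadic cubes covering the support of $g$ and iterate \eqref{rec}. The process stops because $\mathcal M_P=0$ for small $P$. The triples of the cubes that occur form a sparse family, and \eqref{sparse} follows.

To prove \eqref{rec} we may assume that $f$ vanishes outside $3Q$ and that $\langle f\rangle_{3Q,p}=1$. Let $\Omega$ be the open set where the Hardy--Littlewood maximal function of $|f|^p$ exceeds $C_0$, with $C_0$ so large that $|\Omega|\le|Q|/2$. Decompose $\Omega$ into dyadic Whitney cubes $P$, so that
\[
\diam P\le\dist(P,\Omega^c)\le4\diam P .
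\]
Then $\langle f\rangle_{P,p}\ls1$. The Whitney cubes that meet $Q$ are contained in $Q$, and these are the cubes in \eqref{rec}. Write
\[
f=f_0+\sum_{i\in\Z}B_i,\qquad B_i=\sum_{\ell(P)=2^i}\Big(f-\frac1{|P|}\int_Pf\Big)\one_P,
\]
where the sum is over all Whitney cubes of the given size. Then $\|f_0\|_\infty\ls1$.

Let $x\in Q$. If $x$ lies in a Whitney cube $P$ and $2^j<\ell(P)$, then $M^{(j)}f(x)\le\mathcal M_Pf(x)$. In all other cases $\dist(x,\Omega^c)\le5\sqrt d\,2^j$, so every Whitney cube within distance $2^{j+1}$ of $x$ has side length at most $2^{j+2}$. Hence, almost everywhere on $Q$,
\[
\mathcal M_Qf\le\sum_{P\subset Q}\mathcal M_Pf+C+\sum_{s\ge-2}\sup_jM^{(j)}B_{j-s}.
\]
By Lemma \ref{nc}, rescaled and with $\rho=2^{-s}$,
\[
\big\|\sup_jM^{(j)}B_{j-s}\big\|_q^q\le\sum_j\|M^{(j)}B_{j-s}\|_q^q\ls2^{-\eps s}\sum_j\sum_{\ell(P)=2^{j-s}}|P|\le2^{-\eps s}|Q| .
\]
We sum in $s$ and apply H\"older's inequality on $Q$ to obtain \eqref{rec}.
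\end{proof}

\noindent{\it Remark.} The same recursion proves \eqref{sparse} for the lacunary operator $\sup_j|A_{2^j}f|$ at all points with $p<q$ of the closed triangle with vertices $(0,0)$, $(1,1)$, $(\frac d{d+1},\frac1{d+1})$. The interior is again due to Lacey \cite{La}. Here Theorem \ref{thm} is not needed. It suffices to prove \eqref{gain} for $A_1$ at the third vertex, and for this one uses Stein's analytic family of kernels $(1-|x|^2)_+^{z-1}/\Gamma(z)$. For $\operatorname{Re}z=-\frac{d-1}2$ they are bounded convolutors on $L^2$. For $\operatorname{Re}z=1$ they are bounded and have gradient $O(|1-|x||^{-1})$, so the proof of \eqref{infty} gives an $X_1\to L^\infty$ bound $O(\rho\log(8/\rho))$. The constants grow at most exponentially in $|\operatorname{Im}z|$, and analytic interpolation at $z=0$ gives the claim.

\subsection*{The wave equation}
Rogers and Villarroya \cite{RV} proved that $f\mapsto\sup_{t\in\R}|e^{it|D|}f|$ maps $H^s$ to $L^q$ when $q\ge q_0$ and $s>d(\frac12-\frac1q)$, and that these ranges are sharp except for the endpoint in $s$. Endpoint bounds were later obtained by Cho, Lee and Li \cite{CLL}. To our knowledge the critical case $q=q_0$ has remained open.

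\begin{corollary}
For $d\ge2$,
\[
\Big\|\sup_{t\in\R}|e^{it|D|}f|\Big\|_{L^{\frac{2(d+1)}{d-1}}(\R^d)}\ls\|f\|_{\dot H^{\frac d{d+1}}(\R^d)} .
\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm} with $T_k=W_k$, $(p_1,q_1)=(2,q_0)$, $a_0=a_1=0$, $\lambda=0$ and $r=1$, and with $f_k=2^{kd/(d+1)}\widetilde\Pi_kf$. The left side is then $\ls(\sum_k\|f_k\|_2^{q_0})^{1/q_0}$. Since $q_0>2$, this is controlled by the Sobolev norm.
\end{proof}

\end{document}
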